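\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\qed}{\hfill$\square$\par\bigskip}
\title{Asymptotically Conical Special Lagrangian Submanifolds with Prescribed Cone and Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract:} Pacini [P1] described the deformations of a given asymptotically conical special Lagrangian (SL) submanifold. We solve the corresponding existence problem in $\C^n$, $n\geq 3$, up to the addition of planar ends. A compact manifold bounding the link of an SL cone can be realized, after removing finitely many points, if and only if an obvious bundle obstruction vanishes. In dimension 3 it always does. We deduce a Runge approximation theorem, and a criterion for an open manifold to admit an SL immersion in $\C^n$. We also show that every closed oriented 3-manifold is a connected summand of a closed embedded SL submanifold of one fixed flat torus.

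\section{Introduction}

Asymptotically conical (AC) special Lagrangian (SL) submanifolds of $\C^n$ are the local models for the degeneration of smooth SL submanifolds to singular ones. Pacini [P1] and Marshall [M] proved that they form smooth moduli spaces, and computed the dimension from the topology of the submanifold and the spectrum of its link. That theory needs a first example to start from.

\medskip
\textbf{Question:} For which manifolds, and for which cones, do AC SL submanifolds exist?
\medskip

The classical examples are explicit, such as those of Harvey and Lawson [HL] and the necks of Lawlor [La]. Pacini [P2] obtained examples with arbitrarily many planar ends by gluing. To our knowledge, every previous example with only planar ends is a punctured sphere or a punctured connected sum of copies of $S^1\times S^{n-1}$. More flexible constructions are known if the submanifold may have a boundary [DG], or if the ambient metric may be chosen [B].

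In the other direction, Haskins and Pacini [HP] found SL cones with no AC SL smoothing. They also studied the ``soft'' problem of filling a cone by a Lagrangian of Maslov class zero, and reduced it to the extension of a trivialization of the complexified tangent bundle.

Our main result is that the SL problem and the soft problem have the same answer, once additional planar ends are allowed. Let $X$ be a compact connected oriented $n$-manifold whose boundary, possibly empty, is the link of an SL cone $\cone\subset\C^n$. Theorem \ref{thm_main} states the following.

\begin{quote}
\emph{The interior of $X$, minus some finite set, admits an AC SL immersion with cone $\cone$ and with planar ends at the punctures if and only if the trivialization of $TX\otimes\C$ defined by $\cone$ near $\partial X$ extends over $X$.}
\end{quote}

For $n=3$ the condition always holds. In particular, every closed connected oriented 3-manifold, suitably punctured, is a complete immersed SL submanifold of $\C^3$ with finite total curvature. The method also gives the following.
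\begin{itemize}
\item For $n=3$ and cones with embedded link, the immersion can be replaced by an embedding after adding summands $S^1\times S^2$ (theorem \ref{thm_emb}).
\item Every compact piece of an SL immersion in $\C^n$ is a smooth limit of pieces of complete SL immersions with finitely many planar ends (theorem \ref{thm_runge}).
\item An open oriented $n$-manifold admits an SL immersion in $\C^n$ if and only if its complexified tangent bundle is trivial (theorem \ref{thm_open}).
\item Every closed connected oriented 3-manifold is a connected summand of a closed embedded SL submanifold of $\C^3/\Z[i]^3$ (theorem \ref{thm_torus}).
\end{itemize}

We start from a Lagrangian immersion given by the Gromov--Lees theorem. Its phase may oscillate by many multiples of $\pi$, so it is not an approximate solution. We show that, by attaching very many small necks, its phase can be changed by any function of size at most $\epsilon_0$, where $\epsilon_0$ depends \emph{only on $n$}. The geometry becomes far more complicated in the process. Since $\epsilon_0$ does not depend on the geometry, finitely many repetitions nevertheless remove the phase entirely. This scheme is modelled on Taubes' construction of anti-self-dual metrics on connected sums [T]. The uniformity of $\epsilon_0$ comes from the screening effect of many small holes, familiar from the ``crushed ice'' problem [RT].

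Section \ref{s_def} contains definitions and the soft input. Section \ref{s_pert} proves a perturbation result whose constants are controlled by a single subharmonic function. Section \ref{s_neck} constructs the piece to be attached, and section \ref{s_phase} proves the uniform change of phase. The existence theorems are in section \ref{s_main}, and the compact case is in section \ref{s_torus}.

\textbf{Note:} All manifolds are oriented, and $n\geq3$. Our Laplacian is $\Delta=\mathrm{div}\,\mathrm{grad}$. We fix a smooth cut-off function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\section{Asymptotically conical Lagrangian submanifolds}\label{s_def}

On $\C^n$ let $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$, $\omega=d\lambda$ and $\Omega=dz_1\wedge\dots\wedge dz_n$. A Lagrangian immersion $\phi:L\to\C^n$ is \emph{graded} if it comes with a function $\theta:L\to\R$, its \emph{phase}, such that $\phi^*\Omega=e^{i\theta}vol$. It is SL if $\theta=0$. Its mean curvature vector is $\Delta\phi=J\nabla\theta$, cf.\ [HL]. Its \emph{Liouville class} is $[\phi^*\lambda]\in H^1(L;\R)$. A \emph{framing} of $L$ is a complex trivialization of $TL\otimes\C$. The complexification of $d\phi$ is a framing, which we also denote by $d\phi$.

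A \emph{graph with potential} $\psi$ is a map
$$x\mapsto b+U(x+i\nabla\psi(x)),\qquad b\in\C^n,\ U\in U(n),$$
defined on a domain of $\R^n$. It is Lagrangian. If $\det U=e^{i\alpha}$, its phase is
\begin{equation}\label{e_graph}
\alpha+\mathrm{tr}\arctan D^2\psi=\alpha+\Delta\psi+O(|D^2\psi|^3).
\end{equation}
On an end with radial coordinate $r$, the notation $f=O(r^a)$ includes the bounds $|\nabla^kf|\leq C_kr^{a-k}$ for all $k$.

Let $X$ be a compact $n$-manifold. Identify a collar of $\partial X$ with $(1,\infty]\times\partial X$. An \emph{SL cone on $\partial X$} is an SL immersion $\cone(r,y)=r\iota(y)$ of the open collar, where $\iota$ maps $\partial X$ to $S^{2n-1}$.

\begin{definition}
Let $F$ be a finite subset of the interior of $X$ and let $L=X\setminus(\partial X\cup F)$. A Lagrangian immersion $\phi:L\to\C^n$ is ``AC, with cone $\cone$ and planar ends at $F$'' if:
\begin{enumerate}
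\item $\phi=\cone+O(r^{-1})$ near $\partial X$;
\item each point of $F$ is the centre of a chart $\xi$ such that $\phi=b+Ux+O(r^{-1})$, where $x=\xi/|\xi|^2$, $r=|x|$, $b\in\C^n$ and $U\in U(n)$.
\end{enumerate}
\end{definition}

These are AC Lagrangians of rate 0 in the sense of [P2]. They are proper and complete. We allow $\partial X$ and $F$ to be empty. After a change of parameter of size $O(r^{-1})$, a planar end is a graph whose potential satisfies $\nabla\psi=O(r^{-1})$.

\begin{lemma}\label{l_frame}
The framing of an AC immersion extends, after a homotopy, over the points of $F$.
\end{lemma}
\textbf{Proof}: Near a puncture, $d\phi$ is close to $U\,dx=|\xi|^{-2}U(I-2P)\,d\xi$, where $P$ is the orthogonal projection onto $\R\xi$. The unitary matrices $I+(e^{i\pi s}-1)P$, $0\leq s\leq1$, join $I$ to $I-2P$. \qed

\begin{lemma}\label{l_end}
The potential of a planar end of constant phase satisfies, after subtracting a constant,
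$$\psi=q\,r^{2-n}+O(r^{1-n})$$
for some $q\in\R$, called the ``charge'' of the end. If moreover $\psi\circ\tau=-\psi$, where $\tau$ is the rotation by $\pi/N$ in the $(x_1,x_2)$-plane, then $\psi=O(r^{-N})$.
\end{lemma}
\textbf{Proof}: We use two standard facts about the exterior of a ball in $\R^n$. If $a\notin\Z$ and $f=O(r^{a-2})$, then $\Delta v=f$ has a solution $v=O(r^a)$. A harmonic function of sublinear growth is a constant plus a series $\sum_{j\geq0}P_j(x)r^{2-n-2j}$, with $P_j$ a homogeneous harmonic polynomial of degree $j$.

Suppose that $\psi=O(r^a)$ for a non-integer $a\leq\frac12$. This holds for $a=\frac12$. By (\ref{e_graph}), $\Delta\psi=O(r^{3a-6})=O(r^{a-4})$, so $\psi$ is harmonic up to an error $O(r^{a-2})$. Iterating gives the first claim. In the symmetric case we average with signs over the powers of $\tau$, so that the harmonic part is also odd under $\tau$. Then $P_j=0$ for $j<N$, and the iteration continues until $\psi=O(r^{-N})$. \qed

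The next lemma is a form of the Gromov--Lees theorem, as used in [HP]. The phase of a framing $\Phi$ is the argument of $\Phi^*\Omega$. It can be changed at will by multiplying one component of $\Phi$ by an $S^1$-valued function.

\begin{lemma}\label{l_soft}
Let $V$ be an $n$-manifold and $Y\subset V$ a closed domain, possibly empty, with relatively compact complement. Let $\phi_0$ be a graded Lagrangian immersion of a neighbourhood of $Y$. Suppose that its framing extends to a framing $\Phi$ of $V$, and that its Liouville class extends to $a\in H^1(V;\R)$. Then $\phi_0|_Y$ extends to a graded Lagrangian immersion $\phi$ of $V$ with Liouville class $a$. If the phase of $\Phi$ is a real function extending that of $\phi_0$, we may take $d\phi$ homotopic to $\Phi$.
\end{lemma}
\textbf{Proof}: By the preceding observation, we may assume the last hypothesis. Represent $a$ by a closed form. We look for a pair $(\phi,f)$ with $\phi^*\lambda=a+df$, given such a pair near $Y$. On a ball, where $a=df'$, this asks for a Legendrian immersion $(\phi,f+f')$ into $\C^n\times\R$.

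The relative $h$-principle for Legendrian immersions ([G], [EM, chapter 16]) says that a Legendrian immersion given near a subpolyhedron extends whenever its framing does, in the prescribed relative homotopy class. We apply it over the simplices of a triangulation, one at a time. This yields $\phi$ with $d\phi$ homotopic to $\Phi$ relative to $Y$. The real lift of the phase follows the homotopy. \qed

\section{The Laplace operator and the phase equation}\label{s_pert}

Let $\phi:L\to\C^n$ be a complete graded Lagrangian immersion. Let $h=\langle I\!I(\cdot,\cdot),J\cdot\rangle$ be its second fundamental form, a symmetric 3-tensor. If $\eta$ is a closed 1-form with $|h||\eta|$ small, let $v$ be the small solution of the algebraic equation $v^\flat-\frac12h(v,v,\cdot)=\eta$, and set
$$\phi_\eta:=\phi+J\,d\phi(v).$$
A direct computation gives
$$\phi_\eta^*\lambda=\phi^*\lambda-\eta+\tfrac12d\langle\phi,d\phi(v)\rangle,\qquad d\phi_\eta=d\phi\circ(I-h_v+i\nabla v),$$
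where $h_v=h(v,\cdot,\cdot)$. Thus $\phi_\eta$ is Lagrangian, with phase
\begin{equation}\label{e_phase}
\theta+\arg\det(I-h_v+i\nabla v)=\theta+\mathrm{div}\,\eta+Q(\eta).
\end{equation}
Here $Q$ is a universal smooth function of $h,\nabla h,\eta,\nabla\eta$. It vanishes to second order in $(\eta,\nabla\eta)$ and is invariant under dilations. For $\eta=du$ we write $\phi_u$ and $Q(u)$. The immersion $\phi_u$ has the same Liouville class as $\phi$ and, for small $u$, a homotopic framing.

\begin{definition}
A ``$\Lambda$-scale'' for $\phi$ is a $\Lambda$-Lipschitz function $\rho:L\to[1,\infty)$ such that $|\nabla^kh|\leq\Lambda\rho^{-1-k}$ for $k=0,1,2$.
\end{definition}

In this section $c,C$ depend only on $n$ and $\Lambda$. Let $V_p$ be the intrinsic ball of radius $c\rho(p)$ about $p$. For small $c$, the ball $2V_p$ is a graph over its tangent plane, with uniform bounds after rescaling by $\rho(p)^{-1}$. In this rescaled metric on $V_p$, let $|f|_p$ be the $C^{0,1/2}$ norm of $f$, and let $[u]_p$ be the $C^{2,1/2}$ norm of $u-u(p)$. Interior elliptic estimates give
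\begin{equation}\label{e_schauder}
[u]_p\leq C\min\Big\{\sup_{2V_p}|u|,\ \rho(p)^{1-\frac n2}\|du\|_{L^2(2V_p)}\Big\}+C\rho(p)^2\sup_{q\in2V_p}|\Delta u|_q.
\end{equation}
If $[u]_p,[u']_p\leq c\rho(p)^2$, then rescaling also gives
\begin{equation}\label{e_quad}
|Q(u)-Q(u')|_p\leq C\rho(p)^{-4}\big([u]_p+[u']_p\big)[u-u']_p.
\end{equation}

\begin{prop}\label{p_pert}
Let $\rho$ be a $\Lambda$-scale for $\phi$ and let $A\geq1$. Suppose that there is a $C^2$ function $w$ on $L$, called a ``barrier'', with
$$|w|\leq A,\qquad \Delta w\geq\rho^{-5/2}.$$
Let $f$ be smooth, with $|f|+\rho|df|\leq\epsilon\rho^{-5/2}$ and $\epsilon\leq cA^{-2}$. Then there is a smooth function $u$, with $|u(p)|+[u]_p\leq CA\epsilon$ for all $p$, such that $\phi_u$ is an immersion with phase $\theta+f$.

If $\phi$ is AC, $\rho$ is comparable to $r$ at infinity and $f=O(r^{-2})$, then $\phi_u$ is AC with the same cone and asymptotic planes.
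\end{prop}
\textbf{Proof}: Set $\|g\|:=\sup_p\rho(p)^{5/2}|g|_p$. Solve $\Delta u=g$ with zero boundary values on an exhaustion of $L$. The functions $\pm u+\|g\|(w-A)$ are subharmonic, so $|u|\leq2A\|g\|$. The solutions therefore converge to $\mathcal Gg$, where $\mathcal G$ is the right inverse of $\Delta$ given by the minimal Green's function. By (\ref{e_schauder}), $[\mathcal Gg]_p\leq CA\|g\|$.

By (\ref{e_quad}) and $\rho\geq1$, the map $g\mapsto f-Q(\mathcal Gg)$ has Lipschitz constant at most $C'A^2\epsilon$ on the ball $\|g\|\leq C\epsilon$. For small $c$ it is thus a contraction of that ball. Let $g$ be its fixed point and set $u=\mathcal Gg$. By (\ref{e_phase}), $\phi_u$ has phase $\theta+f$. Elliptic regularity shows that $u$ is smooth. On an AC end, the higher Schauder estimates at scale $r$ give $u=O(1)$, so $\phi_u-\phi=O(r^{-1})$. \qed

We record two sources of barriers. First, on a non-compact connected AC manifold, $\Delta$ is an isomorphism between the weighted spaces of rates $a$ and $a-2$, for $2-n<a<0$ ([P1, section 4.1], [P2, section 2.2]). Hence a barrier exists for every scale comparable to $r$. There are also bounded harmonic functions with any prescribed constant limits along the ends.

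Second, for $z\in\C^n$ let $s_z:=1+|\phi-z|^2$. Since $\Delta s_z=2n+2\langle\phi-z,J\nabla\theta\rangle$ and $|ds_z|^2\leq4s_z$, we have
\begin{equation}\label{e_ext}
\Delta\big(-s_z^{-1/4}\big)\geq\tfrac14s_z^{-5/4}\big(2n-5-2|\phi-z||d\theta|\big).
\end{equation}
Notice that $2n-5\geq1$.

\begin{lemma}\label{l_move}
The asymptotic planes of an AC SL immersion $\phi$ can be moved independently by any elements of $SU(n)\ltimes\C^n$ close to the identity. The resulting AC SL immersion $\phi'$ has the same cone, and $|\phi'-\phi|/(1+|\phi|)$ and $|d\phi'-d\phi|$ are uniformly small.
\end{lemma}
\textbf{Proof}: Move each planar end rigidly. Over a fixed annulus, the old and new ends are graphs with nearby potentials, and we interpolate between these. The metric and $h$ change slightly, and only on a compact set. So twice a barrier for $\phi$ is still a barrier. The phase is small and compactly supported, and proposition \ref{p_pert} removes it. \qed

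\section{Lawlor necks and the building block}\label{s_neck}

Any pair of transverse SL planes $(\Pi,\Pi')$ is $SU(n)$-equivalent to a pair
$$\big(\R^n,\ \mathrm{diag}(e^{i\varphi_1},\dots,e^{i\varphi_n})\R^n\big),\qquad 0<\varphi_j<\pi,\quad \textstyle\sum\varphi_j=k\pi.$$
The integer $k$ is locally constant, and exchanging the planes replaces it by $n-k$. We call $(\Pi,\Pi')$ a \emph{Lawlor pair} if $k=1$. For $n=3$, any two transverse SL planes form a Lawlor pair in one of the two orders.

For each Lawlor pair and each $q>0$ there is a \emph{Lawlor neck} ([La], see also [J]). It is an SL embedding of the twice punctured $S^n$, with planar ends asymptotic to $\Pi$ and $\Pi'$, of charges $-q$ and $q$ respectively.

The following gluing result is due to Pacini [P2]. We include a proof because we need an equivariant version.

\begin{lemma}\label{l_surg}
Let $\phi:L\to\C^n$ be an AC SL immersion, with $L$ possibly disconnected. At each of finitely many distinct points $z_j\in\C^n$, choose two sheets of $\phi$ whose tangent planes form a Lawlor pair. Then the manifold obtained by taking the connected sums of these sheets admits a sequence of AC SL immersions $\phi_\nu$ with the following properties.
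\begin{enumerate}
\item They have the same cone and asymptotic planes as $\phi$.
\item The necks shrink to the points $z_j$. Away from them, $\phi_\nu\to\phi$ uniformly in $C^1$ and locally smoothly.
\item If no third sheet passes through $z_j$, then $\phi_\nu$ has no self-intersections in a fixed ball about $z_j$.
\end{enumerate}
\end{lemma}
\textbf{Proof}: Take $D$ large, and then $t$ much larger. Near $tz_j$, each chosen sheet of $t\phi$ is a graph over the disc $|x|\leq2D$ in its tangent plane. Its potential $f$ tends smoothly to zero as $t\to\infty$. Insert a fixed Lawlor neck, using the potential $\chi(|x|/D)\psi+(1-\chi(|x|/D))f$, where $\psi$ is the potential of the corresponding end of the neck. The phase is then supported in the annuli $D\leq|x|\leq2D$, where $|\theta|+D|d\theta|\leq CD^{-n}$.

The function $\rho=\min_js_{tz_j}^{1/2}$ is a $\Lambda$-scale, with $\Lambda$ independent of $D$ and $t$. By (\ref{e_ext}), $w=-16\sum_js_{tz_j}^{-1/4}$ is a barrier. Indeed, on the $j$-th annuli the $j$-th term contributes at least $2\rho^{-5/2}$ to $\Delta w$, while the other contributions tend to zero as $t\to\infty$. So proposition \ref{p_pert} removes the phase, with $A$ fixed and $\epsilon=CD^{5/2-n}$. Now rescale by $1/t$ and let $D\to\infty$. This gives (1) and (2).

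In case (3), consider two points $p,p'$ of the glued manifold whose images lie in a ball of radius $ct$ about $tz_j$. If these images are at distance less than $c'\rho(p)$, then $p'\in V_p$. Here $c,c'$ are independent of $D$ and $t$, because the neck is embedded and its planes are transverse. The correction tends to zero in the rescaled $C^1$ norms, so it creates no self-intersections there. \qed

A single neck cannot serve as our building block, because its ends decay too slowly. We cancel the leading terms by symmetry.

\begin{lemma}\label{l_block}
For each $N\geq2$ there is an AC SL immersion $\beta:B\to\C^n$ of a finitely punctured $S^n$, one of whose planar ends, the ``principal end'', is a graph $x+i\nabla\psi$ over $\R^n$ with $\psi=O(r^{-N})$.

If $N\geq n$, there is a positive bounded harmonic function $\zeta$ on $B$ with $\zeta=r^{2-n}+O(r^{1-n})$ on the principal end.
\end{lemma}
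\textbf{Proof}: Let $\tau$ be as in lemma \ref{l_end}, and set $z_j=\tau^je_1$ for $j=1,\dots,2N$. Apply lemma \ref{l_surg} at the points $z_j$ to the disjoint union of $\R^n$ and the planes $z_j+e^{(-1)^ji\pi/n}\R^n$.

The map $S(z)=\tau\bar z$ preserves this configuration, and satisfies $S^*\omega=-\omega$ and $S^*\Omega=\bar\Omega$. We insert one neck and transport it by the powers of $S$. Then $S$ acts isometrically on the glued manifold, reversing the signs of $\theta$ and $h$. If $u$ is odd under $S$, then $\phi_u$ is equivariant and $Q(u)$ is odd. Since $\mathcal G$ commutes with isometries, the fixed point in proposition \ref{p_pert} is odd. The end asymptotic to $\R^n$ therefore has $\psi\circ\tau=-\psi$, and lemma \ref{l_end} applies.

Let $\zeta$ be the harmonic function with limit 0 on the principal end and 1 on the others. It is positive. On the principal end the metric is Euclidean up to $O(r^{-2N-4})$. So, as in lemma \ref{l_end}, $\zeta=q\,r^{2-n}+O(r^{1-n})$ there. Comparison with $r^{2-n}+r^{3/2-n}$, which is subharmonic far out, shows that $q>0$. Divide by $q$. \qed

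\section{Changing the phase by a definite amount}\label{s_phase}

We call a graded AC immersion of a connected manifold \emph{admissible} if its phase has compact support. This includes all graded Lagrangian immersions of closed connected manifolds. Since $n\geq3$, removing points or balls does not change $H^1$.

\begin{prop}\label{p_step}
There is $\epsilon_0>0$, depending only on $n$, with the following property. Let $\phi:L\to\C^n$ be admissible, and let $\theta^*$ be a smooth compactly supported function with $|\theta^*-\theta|\leq\epsilon_0$. Let $K_0\subset L$ be a compact set disjoint from the supports of $\theta$ and $\theta^*$.

Then there are a finite set $F'\subset L\setminus K_0$ and an admissible immersion $\phi'$ of $L\setminus F'$, with planar ends at $F'$, such that:
\begin{enumerate}
\item $\sup|\theta'|\leq\sup|\theta^*|+\epsilon_0/2$, and $\theta'\equiv0$ if $\theta^*\equiv0$;
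\item $\phi'$ has the same cone and Liouville class as $\phi$, and $d\phi'$ is homotopic to $d\phi$ on $L\setminus F'$;
\item $\theta'=0$ near $K_0$, and $\phi'$ is as close to $\phi$ as we wish in $C^\infty$ near $K_0$.
\end{enumerate}
\end{prop}
\textbf{Proof}: Fix $B,\beta,\psi,\zeta$ from lemma \ref{l_block}, with $N=2n+1$. The order in which the parameters are chosen is essential.
\begin{itemize}
\item The constants $c,C$ depend only on $n$.
\item The number $R$ is large, depending only on $n$, and $\epsilon_0:=R^{-2n-3}$.
\item The dilation factor $t$ is chosen last, and is large in terms of all the data.
\end{itemize}
Choose a non-empty compact domain $K\subset L\setminus K_0$ with smooth boundary, containing both supports. (If the supports are empty there is nothing to prove.) We give $L$ the metric induced by $t\phi$, and set $d:=\dist(\cdot,K)$. Let $P$ be a maximal $10R$-separated subset of $K$. As $t\to\infty$, the balls of radius $20R$ about points of $K$ converge smoothly and uniformly to flat balls.

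\medskip
\textbf{Step 1} \emph{Attaching the blocks.}

For $p\in P$ let $\alpha_p=\theta(p)-\theta^*(p)$. Choose $U_p\in U(n)$ such that $e^{i\alpha_p/n}U_p\R^n$ is the oriented tangent plane at $p$. Then $\det U_p=e^{i\theta^*(p)}$. Near $p$, the immersion $t\phi$ is a graph
$$t\phi(p)+U_p(x+i\nabla f_p),\qquad|x|\leq4R,$$
where $f_p-\frac12\tan(\alpha_p/n)|x|^2\to0$ smoothly as $t\to\infty$, uniformly in $p$. Hence $|D^kf_p|\leq C\epsilon_0R^{2-k}$ for $k\leq5$. On $R\leq|x|\leq2R$, the potential $\psi$ obeys the same bounds. The discs $\{|x|\leq4R\}$ are disjoint in $L$.

Let $B_R$ be $B$ with the part $|x|>R$ of its principal end removed, and let $\chi_R=\chi(|x|/R)$. Replace each disc $\{|x|\leq R\}$ by the \emph{block} $t\phi(p)+U_p\beta|_{B_R}$. On the \emph{annulus} $R\leq|x|\leq2R$, use the potential $\chi_R\psi+(1-\chi_R)f_p$. Since $B$ is a punctured sphere, we obtain a graded AC immersion $\tilde\phi$ of $L\setminus F'$, for a finite set $F'$. Let $\tilde\theta$ be its phase.

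Given a function $g$ on $L$, define $\hat g$ on $L\setminus F'$ to be $g(p)$ on the block at $p$, $\chi_Rg(p)+(1-\chi_R)g$ on its annulus, and $g$ elsewhere. Set $f:=\widehat{\theta^*}-\tilde\theta$. This function vanishes on the blocks and where $d\geq3R$. By (\ref{e_graph}), and since $|d\theta|+|d\theta^*|\to0$ as $t\to\infty$,
$$|f|+R|df|\leq C\epsilon_0.$$

We now choose a scale. Fix a scale $\rho_B$ for $\beta$ which is comparable to $1+|\beta|$ and equals $|x|$ far out on the principal end. In the metric of the undilated immersion $\phi$, let $\sigma$ be a small multiple of $1+\dist(\cdot,o)$, for some $o\in L$. We take it 1-Lipschitz, with $|\nabla^kh|\leq\sigma^{-1-k}$ for $k\leq2$. Set
$$\rho:=\rho_B\ \mbox{ on the blocks},\qquad\rho:=\min\{\max(R,d/3),\,t\sigma\}\ \mbox{ elsewhere}.$$
For large $t$, we have $\rho=R$ at all points outside the blocks where $d\leq3R$. Thus $\rho$ is a $\Lambda$-scale for $\tilde\phi$, with $\Lambda$ depending only on $n$, and
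\begin{equation}\label{e_err}
|f|+\rho|df|\leq CR^{-2n-\frac12}\rho^{-5/2}.
\end{equation}
The next two steps construct a barrier $w$ with $|w|\leq CR^n$.

\medskip
\textbf{Step 2} \emph{There is a $C^2$ function $w_0$ on $L$ such that $|w_0|\leq CR^2$ everywhere, $R^{-1}|dw_0|+|\nabla^2w_0|\leq C$ on the discs $\{|x|\leq4R\}$, and $\Delta w_0\geq\rho^{-5/2}$ outside the discs $\{|x|\leq R\}$.}

We first treat the region away from $K$. Choose $s_0>0$, independent of $t$, such that $d$ is smooth and $|\Delta d|\leq1/(2d)$ on $\{0<d\leq2s_0t\}$. Fix a smooth function $\mu$ on $[0,\infty)$ which is constant on $[0,\frac12]$ and equals $32s^{-1/2}$ for $s\geq1$. Then
$$\Delta\mu(d)\geq16\,d^{-5/2}\geq(d/3)^{-5/2}\qquad\mbox{for }1\leq d\leq2s_0t.$$
Choose also a bounded smooth function $w_\infty$ whose Laplacian, in the metric of $\phi$, is at least $\sigma^{-5/2}$ outside $K$. For non-compact $L$, this exists by section \ref{s_pert}. For closed $L$, solve Poisson's equation, adjusting the right-hand side inside $K$ so that it has mean zero. In the dilated metric, $\Delta(t^{-1/2}w_\infty)\geq(t\sigma)^{-5/2}$ outside $K$. Set
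$$w_1:=\chi\big(d/(s_0t)\big)\,\mu(d)+C_L\,t^{-1/2}w_\infty.$$
On $\{d\geq s_0t\}$, both $\rho^{-5/2}$ and the Laplacian of the first term are bounded by a multiple of $(t\sigma)^{-5/2}$ which is independent of $t$. So for a suitable $C_L\geq1$, independent of $t$, we have $\Delta w_1\geq\rho^{-5/2}$ wherever $d\geq1$. The constant $C_L$ depends on the geometry, but the term containing it tends to zero as $t\to\infty$. Hence, for large $t$, $|w_1|\leq C$ on $L$, and $w_1$ has $C^2$ norm at most $C$ on $\{d\leq5R\}$.

We now treat the region near $K$. Fix a $C^2$ function $\kappa$ on $[0,\infty)$ which is constant near 0 and equals $(12-s)_+^{50n}$ for $s\geq\frac12$. For $s\geq\frac12$ we have $\kappa'\leq0$ and $\kappa''+2n\kappa'/s\geq0$, and the latter expression is at least 1 if also $s\leq11$. Set
$$w_2:=R^2\sum_{p\in P}\kappa\big(\dist(\cdot,p)/R\big).$$
At most $C$ terms are non-zero at any point, so $R^{-2}|w_2|+R^{-1}|dw_2|+|\nabla^2w_2|\leq C$. On the support of each term, $\Delta\dist(\cdot,p)\leq2n/\dist(\cdot,p)$. Every point with $d\leq1$ lies within $11R$ of $P$. Thus, outside the discs $\{|x|\leq R\}$, we have $\Delta w_2\geq0$, and $\Delta w_2\geq1$ where $d\leq1$. The function $w_0:=w_1+Cw_2$ has the required properties.

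\medskip
\textbf{Step 3} \emph{A barrier for $\tilde\phi$.}

From now on, $\Delta$ refers to $\tilde\phi$. Extend $\chi_R$ by 1 on the block at $p$, and by 0 outside that block and its annulus. Set
$$w_p:=-C\chi_R\,\big(1+|\tilde\phi-t\phi(p)|^2\big)^{-1/4}.$$
By step 2 and (\ref{e_ext}), the Laplacian of $\hat w_0+\sum_pw_p$ is at least $\rho^{-5/2}$ everywhere except on the annuli. On the annuli it is at least $-C$. We use the other ends of the blocks to absorb this defect.

Let $\zeta_R:=R^{n-2}\zeta$ on the block at $p$, and use the same function of $x$ on $R\leq|x|\leq4R$. Rescale the latter region by $1/R$. As $R\to\infty$, its metric tends to the Euclidean one in $C^1$, and $\zeta_R$ tends to $|x/R|^{2-n}$ in $C^2$, at rates depending only on $n$. Thus, on this region,
$$\zeta_R\leq2,\qquad R^2|d\zeta_R|^2\geq c,\qquad R^2|\Delta\zeta_R|\to0\ \mbox{ as }R\to\infty.$$
Fix a convex $C^2$ function $\Psi$ which equals $(s-3^{2-n})_+^3$ for $s\leq2$ and is affine for $s\geq3$. Notice that $0\leq\Psi'\leq\Psi''$ for $s\leq2$. The function $b_p:=R^2\Psi(\zeta_R)$ vanishes near $|x|=4R$, so it extends by zero. It satisfies $0\leq b_p\leq CR^n$ and
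$$\Delta b_p=\Psi''R^2|d\zeta_R|^2+\Psi'R^2\Delta\zeta_R.$$
On the block, $\zeta_R$ is harmonic, so $\Delta b_p\geq0$. On $R\leq|x|\leq4R$ we get $\Delta b_p\geq\frac c2\Psi''(\zeta_R)\geq0$. On the annulus this is at least some $c'>0$, because $2^{2-n}>3^{2-n}$. Therefore
$$w:=\hat w_0+\sum_{p\in P}(w_p+Cb_p)$$
is a barrier. The summands for different $p$ have disjoint supports, so $|w|\leq A:=CR^n$.

\medskip
\textbf{Step 4} \emph{Conclusion.}

By (\ref{e_err}), proposition \ref{p_pert} applies as soon as $CR^{-2n-1/2}\leq cR^{-2n}$. This condition on $R$ depends only on $n$. We obtain an AC immersion $t^{-1}\tilde\phi_u$ with phase $\widehat{\theta^*}$.

Near $K_0$ this immersion equals $\phi_{u/t^2}$, and $\rho$ is comparable to $t$. So $u/t^2\to0$ there in $C^{2,1/2}$ for the metric of $\phi$, and hence in $C^\infty$ by elliptic regularity. This gives (3).

Outside the discs, the immersion is a small exact perturbation of $\phi$. It thus has the same Liouville class, and a homotopic framing there. By lemma \ref{l_frame}, the two framings differ by a map $L\to GL(n,\C)$. This map is null-homotopic outside the discs, hence also on $L$ minus one point of each disc, and so on $L\setminus F'$. This gives (2).

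If $\theta^*\equiv0$, we are done. Otherwise each new end has a constant phase $\alpha=\theta^*(p)$, which we must bring to zero at infinity. Cut off its potential so far out that the phase changes by less than $\epsilon_0/2$. Beyond the cut-off, the end is a plane $b+Ux$. Replace this plane by
$$x\mapsto b+e^{i\gamma(|x|)}Ux,$$
where $\gamma$ goes monotonically from 0 to $-\alpha/n$, is eventually constant, and satisfies $|r\gamma'|\leq\epsilon_0/2$. This is a Lagrangian immersion with phase $\alpha+n\gamma+\arctan(r\gamma')$. That phase vanishes near infinity and has modulus at most $|\alpha|+\epsilon_0/2$. This gives (1), without affecting (2) and (3). \qed

\begin{corollary}\label{c_iter}
Let $\phi:L\to\C^n$ be admissible, and SL near a compact set $K_0$. Then, for some finite set $F'\subset L\setminus K_0$, there is an AC SL immersion of $L\setminus F'$ with planar ends at $F'$. It has the same cone and Liouville class as $\phi$ and a homotopic framing, and it is as close to $\phi$ as we wish near $K_0$.
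\end{corollary}
\textbf{Proof}: Let $m=\sup|\theta|$. If $m\leq\epsilon_0$, apply proposition \ref{p_step} with $\theta^*=0$. Otherwise apply it with $\theta^*=(1-\epsilon_0/m)\theta$. This lowers $m$ by at least $\epsilon_0/2$, so after finitely many repetitions we reach the first case. \qed

\section{Existence of asymptotically conical SL submanifolds}\label{s_main}

\begin{theorem}\label{thm_main}
Let $X$ be a compact connected oriented $n$-manifold, $n\geq3$, with possibly empty boundary. Let $\cone$ be an SL cone on $\partial X$. The following are equivalent.
\begin{enumerate}
\item For some finite set $F$, the manifold $X\setminus(\partial X\cup F)$ admits an AC SL immersion in $\C^n$ with cone $\cone$ and planar ends at $F$.
\item The framing $d\cone$ extends from a neighbourhood of $\partial X$ over the interior of $X$.
\end{enumerate}
If these hold, the Liouville class of the immersion can be any $a\in H^1(X;\R)$. For $n=3$ they always hold.
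\end{theorem}
\textbf{Proof}: Assume (1). The framing $d\phi$ is close to $d\cone$ near $\partial X$, and it extends over $F$ by lemma \ref{l_frame}. This gives (2).

Assume (2). If $X$ is closed, lemma \ref{l_soft} gives an admissible immersion with Liouville class $a$, and corollary \ref{c_iter} applies.

Otherwise, let $\eta$ be the harmonic 1-form on the link representing $-a|_{\partial X}$. Pulled back to the cone, it is closed, divergence-free and $O(r^{-1})$. Far out, $\cone_\eta$ is therefore a Lagrangian end asymptotic to $\cone$, with Liouville class $a|_{\partial X}$. By (\ref{e_phase}), its phase is $O(r^{-4})$. Lemma \ref{l_soft} extends it to a graded AC immersion of the interior of $X$, with Liouville class $a$. Apply proposition \ref{p_pert} with $f=-(1-\chi(r/r_1))\theta$. This is possible for large $r_1$, since we may take $\epsilon=Cr_1^{-3/2}$. The result is admissible, and corollary \ref{c_iter} applies again.

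If $n=3$, then $TX$ is trivial. In an oriented trivialization, $d\cone$ defines a map from the surface $\partial X$ to the complex matrices of positive determinant. These retract onto $SU(3)$, which is 2-connected, so the map extends. \qed

\begin{corollary}
A closed connected oriented $n$-manifold $X$ admits, after removing finitely many points, a complete SL immersion in $\C^n$ with planar ends if and only if $TX\otimes\C$ is trivial. Such an immersion has finite total curvature $\int|h|^n$.

For $n=4$, the condition is that $X$ have signature zero. For each $n\geq4$, every finitely presented group is the fundamental group of such a submanifold.
\end{corollary}
\textbf{Proof}: On a planar end, $h=O(r^{-3})$, so the total curvature is finite. For $n=4$, the $SU(4)$-bundle $TX\otimes\C$ is classified by $c_2=-p_1(X)$, which is $-3$ times the signature. For $n\geq4$, any finitely presented group is the fundamental group of the boundary of a regular neighbourhood of a 2-complex in $\R^{n+1}$. That boundary is stably parallelizable, and a stably trivial complex bundle of rank $n$ on an $n$-manifold is trivial. \qed

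We say that an AC immersion is \emph{embedded at infinity} if the link of $\cone$ and the links of the directions of the asymptotic planes are embedded and pairwise disjoint. Its self-intersections then lie in a compact set, and this remains so under the small perturbations used below.

\begin{theorem}\label{thm_emb}
In theorem \ref{thm_main}, assume (2), and suppose that the link of $\cone$ is embedded. Then the immersion can be chosen embedded at infinity, with finitely many transverse double points as its only self-intersections.

If $n=3$, then for some $b\geq0$ the interior of $X\#\,b(S^1\times S^2)$, minus a finite set, admits an AC SL embedding with cone $\cone$ and planar ends at the punctures.
\end{theorem}
\textbf{Proof}: Take $\phi:L\to\C^n$ from theorem \ref{thm_main}. The group $SU(n)$ is transitive on $S^{2n-1}$ and links have dimension $n-1$. So, by lemma \ref{l_move} and general position, we may assume that $\phi$ is embedded at infinity. We will add further ends in order to create enough deformations.

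Let $Z\subset L$ be the compact set of points which share their image with another point. We claim that $Z$ has measure zero. Otherwise, by real analyticity, two sheets would coincide on an open set. The set of points near which this happens is open and closed, so we would have $Z=L$, which is not compact.

Let $G$ be the Green's function of $L$ which decays at infinity. For distinct points $q_1,\dots,q_l\in Z$, the vectors
$$\big(dG(\cdot,p)|_{q_1},\dots,dG(\cdot,p)|_{q_l}\big),\qquad p\in L\setminus Z,$$
span $\bigoplus T^*_{q_i}L$. Indeed, a non-trivial linear relation would give a harmonic function of $p$ on the connected set $L\setminus\{q_i\}$ which is singular at some $q_i$ but vanishes on an open set. The pairs and triples of distinct points with a common image form compact sets. Hence finitely many poles $p_1,\dots,p_m\notin Z$ give this spanning property for all of them.

Through each $\phi(p_j)$, choose an SL plane forming a Lawlor pair with the tangent plane. For generic choices, the union of $L$ and these planes is embedded at infinity, the planes miss $\phi(Z)$, and every multiple point involving a plane is a transverse double point. Apply lemma \ref{l_surg} at the points $\phi(p_j)$. We obtain immersions $\phi_\nu$ of $L$ minus $m$ points.

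For $\phi_\nu$, let $\zeta_j^\nu$ be the harmonic function with a positive limit on the $j$-th new end and limit zero on all other ends, normalized to equal 1 at a fixed point of $L$. By Harnack's inequality, a subsequence converges to a positive harmonic function on $L\setminus\{p_1,\dots,p_m\}$. A small sphere about $p_j$ separates the $j$-th new end from the others. On the side containing the others, (\ref{e_ext}) and the maximum principle give $\zeta_j^\nu\leq C(1+|\phi_\nu|^2)^{-1/4}$. So the limit decays at infinity and is singular at most at $p_j$. By B\^ocher's theorem, it is a positive multiple of $G(\cdot,p_j)$.

Fix a large $\nu$. Apart from transverse double points coming from the planes, the multiple points of $\phi_\nu$ are close to those of $\phi$. At these, the differentials $d\zeta_j^\nu$ have the spanning property. In the spaces of proposition \ref{p_pert}, the implicit function theorem solves
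$$u_s=\textstyle\sum_js_j\zeta_j^\nu+\mathcal Gg_s,\qquad g_s=-Q(u_s),$$
for small $s\in\R^m$. This gives a family $\phi^s$ of AC SL immersions with $\partial\phi^s/\partial s_j=J\nabla\zeta^\nu_j$ at $s=0$. For $l=2,3$ and small $s$, the map $(s,q_1,\dots,q_l)\mapsto(\phi^s(q_i))_i$, defined on tuples of distinct points, is therefore transverse to the diagonal of $(\C^n)^l$. By Sard's theorem, a generic $\phi^s$ has transverse double points and no triple points.

For $n=3$, every transverse double point gives a Lawlor pair. Lemma \ref{l_surg} removes them all, and each one adds a summand $S^1\times S^2$. \qed

The next result shows that being AC imposes no closed condition on compact pieces. For minimal surfaces in $\R^3$, the analogous statement is due to L\'opez [Lo].

\begin{theorem}\label{thm_runge}
Let $\phi_0:M\to\C^n$ be any SL immersion, with $M$ possibly disconnected, and let $K\subset M$ be compact. There is a closed connected manifold $X$, containing a neighbourhood of $K$, such that $\phi_0$ can be approximated in $C^\infty$ near $K$ by complete SL immersions $X\setminus F\to\C^n$ with planar ends. Here $F\subset X\setminus K$ is finite.
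\end{theorem}
\textbf{Proof}: Take a compact domain containing $K$ in its interior. Each of its components has boundary, since $\C^n$ contains no closed minimal submanifolds. Join the components by 1-handles to get a connected manifold $W$. The framing and the Liouville class extend over the handles.

Let $X$ be the double of $W$, and $\pi:X\to W$ the folding map. The bundle $TX$ is glued from two copies of $TW$ by the reflection in the normal direction. After complexification, this reflection is homotopic to the identity, as in lemma \ref{l_frame}. So $TX\otimes\C\cong\pi^*(TW\otimes\C)$, and both the framing and the Liouville class extend to $X$. Apply lemma \ref{l_soft}, relative to a neighbourhood of $K$, and then corollary \ref{c_iter}. \qed

If we give up completeness, the punctures can be eliminated.

\begin{theorem}\label{thm_open}
A connected non-compact oriented $n$-manifold $M$ admits an SL immersion in $\C^n$ if and only if $TM\otimes\C$ is trivial.
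\end{theorem}
\textbf{Proof}: Necessity is clear. Conversely, fix a framing $\Phi$ of phase zero. Exhaust $M$ by compact connected domains $K_j$, starting from a ball, such that no component of $M\setminus K_j$ is relatively compact. We construct SL immersions $\phi_j$ near $K_j$, with zero Liouville class and with $d\phi_j$ homotopic to $\Phi$. The first is flat.

Given $\phi_j$, take a compact connected domain $W$ containing $K_{j+1}$ in its interior. Extend $d\phi_j$ to a framing of $W$ homotopic to $\Phi$. Since $K_j$ is connected, the phase of this framing has a real lift vanishing on $K_j$. As in the previous proof, we obtain an SL immersion $\phi'$ of the double of $W$ minus a finite set $F$. It is close to $\phi_j$ near $K_j$ and has zero Liouville class. Its framing is homotopic to the restriction of a framing of the double which is homotopic to $\Phi$ on $W$.

Each point of $F\cap K_{j+1}$ can be joined to the complement of $K_{j+1}$ by a path avoiding $K_j$. So the double has a diffeomorphism $e$, isotopic to the identity and equal to it near $K_j$, with $e(K_{j+1})\cap F=\emptyset$. Set $\phi_{j+1}=\phi'\circ e$ near $K_{j+1}$. If the successive approximations are good enough, the $\phi_j$ converge to an SL immersion of $M$. \qed

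\textbf{Remarks:}
\begin{enumerate}
\item The number of planar ends cannot be prescribed. An AC SL submanifold whose only end is planar is a plane, by the monotonicity formula. For two transverse planes, exact AC SL smoothings are Lawlor necks [IJO]. Some cones with null-cobordant link admit no AC SL smoothing of rate at most 0 [HP].
\item Our construction uses an enormous number of ends. It does not estimate the least possible number, nor decide when a given cone needs none.
\end{enumerate}

\section{Compact SL submanifolds of a flat torus}\label{s_torus}

Finally, we close up the planar ends with flat tori. Connected sums of SL tori were first constructed by D.~Lee [L1]. The balancing of charges used below is the condition found by Joyce [J]. We carry out the gluing directly, because our asymptotic planes need not pass through a common point.

\begin{theorem}\label{thm_torus}
Let $X$ be a closed connected oriented $n$-manifold with $TX\otimes\C$ trivial. For some $a,b\geq0$, the manifold
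$$X\,\#\,aT^n\,\#\,b(S^1\times S^{n-1})$$
admits an SL immersion in the flat torus $\C^n/\Z[i]^n$. For $n=3$ this applies to every $X$, and the immersion can be taken to be an embedding.
\end{theorem}
\textbf{Proof}: We work in the dilated torus $\C^n/k\Z[i]^n$, with $k$ large. Constants are independent of $k$.

\medskip
\textbf{Step 1} \emph{A balanced configuration.}

Call a plane rational if it is spanned by vectors of $\Z[i]^n$. Matrices with entries in $\mathbb{Q}[i]$ are dense in $U(n)$, by the Cayley transform, and hence also in $SU(n)$. So rational planes are dense among SL planes. Take $\phi$ from the first part of theorem \ref{thm_emb}. By lemma \ref{l_move}, we may assume that its asymptotic planes $b_e+\Pi_e$ have rational directions, and that no three of them meet.

The charges $q_e$ of the ends sum to zero. To see this, truncate each end at $|x|=s$, and cap it with the graph over $|x|\leq s$ with potential $(1-\chi(4|x|/s))\psi_e$. Since $\mathrm{Im}\,\Omega$ is exact and vanishes on $\phi$, its integrals over the caps sum to zero. As $s\to\infty$, these integrals tend to $(2-n)\,vol(S^{n-1})\,q_e$.

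Any two SL planes can be joined by a chain of at least three planes in which consecutive terms form Lawlor pairs. Indeed, the set $\mathcal S$ of those $g\in SU(n)$ for which $(\R^n,g\R^n)$ is a Lawlor pair is open and non-empty. Given $g\in\mathcal S$, some $g^{-j}$ with $j\geq1$ is close to $g$, and so lies in $\mathcal S$. The semigroup generated by $\mathcal S$ therefore contains a neighbourhood of the identity, and is all of $SU(n)$.

Fix an end $e_0$. For each $e\neq e_0$, choose a chain from $\Pi_e$ to $\Pi_{e_0}$ if $q_e>0$, and from $\Pi_{e_0}$ to $\Pi_e$ if $q_e<0$. Take the intermediate planes rational, and transverse to all the other planes. Our flat tori $T_i$ are the images of the planes $b_e+\Pi_e$, and of a plane $kc_\Pi+\Pi$ for each intermediate $\Pi$, with $c_\Pi\in\C^n$ generic.

We use the following \emph{pieces}. One is $\phi$, at the origin. The others are Lawlor necks with charges $\mp|q_e|$, one for each consecutive pair in the chain of $e$, placed at an intersection point of the two tori. The pieces lie at mutual distances comparable to $k$. Each end of each piece is asymptotic to one torus, and on every torus the charges of these ends sum to zero.

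\medskip
\textbf{Step 2} \emph{The approximate solution.}

Let $e$ now range over the ends of all the pieces. Each has a coordinate $x$, centred at a point of its torus, and a potential $\psi_e$ defined for $|x|\geq r_0$. Since the charges balance, each $T_i$ carries a function $g_i$ of mean zero which is harmonic away from these centres and equals $q_e|x|^{2-n}+H_e$ near them, with $H_e$ harmonic. By scaling, $|D^jH_e|\leq C_jk^{2-n-j}$ for $|x|\leq2\delta k$, where $\delta$ is small and fixed.

Join the pieces to the graphs with potentials $g_i$ by using, for $r_0\leq|x|\leq2\delta k$, the potential
$$q_e|x|^{2-n}+\chi\Big(\frac{|x|}{\delta k}\Big)\big(\psi_e-q_e|x|^{2-n}\big)+\Big(1-\chi\Big(\frac{|x|}{r_0}\Big)\Big)H_e.$$
We obtain a graded Lagrangian immersion of a closed connected manifold $Y$ with the stated topology. It is homologous to $\sum T_i$. It has a $\Lambda$-scale $\rho$, with $\Lambda$ fixed, which is comparable to 1 on the compact parts of the pieces, to $|x|$ in the regions above, and to $k$ elsewhere.

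By (\ref{e_graph}) and lemma \ref{l_end}, the phase is $O(k^{2-n})$ for $|x|\leq2r_0$. It is $O(k^{-n}|x|^{-2n})$ for $2r_0\leq|x|\leq\delta k$, and $O(k^{-n-1})$ beyond that. The corresponding derivative bounds hold too. Thus, in the norm $\|f\|:=\sup_p\rho(p)^{n+1/2}|f|_p$,
$$\|\theta\|\leq Ck^{-1/2}.$$

\textbf{Step 3} \emph{The exact solution.}

Suppose that $\|f\|\leq1$. Let $\bar f$ be the mean of $f$, and let $u=u_f$ solve $\Delta u=f-\bar f$. Then $|\bar f|\leq Ck^{-n}$, and $f-\bar f$ is bounded in $L^1\cap L^\infty$.

Let $T_i'$ be $T_i$ minus the balls $|x|<r_0$. A function on $T_i'$ extends over these balls with comparable Dirichlet energy. So the scale-invariant Sobolev--Poincar\'e inequality of $T_i$ gives constants $m_i$ with
$$\|u-m_i\|_{L^{2n/(n-2)}(T_i')}\leq C\|du\|_{L^2}.$$
The same inequality holds on the pieces truncated at $|x|=2r_0$. These overlap the $T_i'$ in fixed annuli, so $|m_i-m_j|\leq C\|du\|_{L^2}$ by connectedness. Hence $u-m_1$ has norm at most $C\|du\|_{L^2}$ in $L^\infty+L^{2n/(n-2)}$. Integration by parts now gives $\|du\|_{L^2}\leq C$, and (\ref{e_schauder}) gives $[u]_p\leq C\rho(p)^{1-n/2}$.

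We have $\rho^{-4}\rho^{2-n}\leq\rho^{-n-1/2}$. So, by (\ref{e_quad}), for large $k$ the map $f\mapsto-\theta-Q(u_f)$ is a contraction of a ball of radius $Ck^{-1/2}$. Its fixed point gives an immersion of small constant phase $-\bar f$. Since $\int_Y\Omega=\sum vol(T_i)>0$, this constant is zero.

\medskip
\textbf{Step 4} \emph{Embeddedness.}

Let $k\to\infty$. Near each piece, the immersion converges to that piece. At scales between 1 and $k$ it converges, after rescaling, to a union of pairwise transverse planes. At scale $k$ it converges to the tori. Near the remaining intersection points of the tori it converges, without rescaling, to pairwise transverse affine planes with no triple point. So for large $k$, its only self-intersections are transverse double points.

For $n=3$ we conclude with a theorem of Y.-I.~Lee [L2] and Joyce [J, section 9]: a closed connected immersed SL 3-fold in a compact Calabi--Yau 3-fold, whose only self-intersections are transverse double points, can be made into an embedded SL 3-fold by inserting Lawlor necks at these points. This only increases $b$. \qed

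\bigskip
\noindent{\Large\textbf{Bibliography}}
\begin{description}
\item[\mbox{[B]}] Bryant, R., Calibrated embeddings in the special Lagrangian and coassociative cases, Ann. Global Anal. Geom., 18 (2000); math.DG/9912246
\item[\mbox{[DG]}] Dimler, B. and Gaia, F., Special Lagrangians with multiple isolated singularities, arXiv:2607.26302
\item[\mbox{[EM]}] Eliashberg, Y. and Mishachev, N., Introduction to the $h$-principle, Graduate Studies in Mathematics 48, AMS, 2002
\item[\mbox{[G]}] Gromov, M., Partial Differential Relations, Springer, 1986
\item[\mbox{[HL]}] Harvey, R. and Lawson, H.B., Calibrated geometries, Acta Math., 148 (1982)
\item[\mbox{[HP]}] Haskins, M. and Pacini, T., Obstructions to special Lagrangian desingularizations and the Lagrangian prescribed boundary problem, Geom. Topol., 10 (2006), pp. 1453--1521
\item[\mbox{[IJO]}] Imagi, Y., Joyce, D. and Oliveira dos Santos, J., Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$, Duke Math. J., 165 (2016)
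\item[\mbox{[J]}] Joyce, D., Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications, J. Differential Geom., 63 (2003), pp. 279--347
\item[\mbox{[La]}] Lawlor, G., The angle criterion, Invent. Math., 95 (1989)
\item[\mbox{[L1]}] Lee, D.A., Connected sums of special Lagrangian submanifolds, Comm. Anal. Geom., 12 (2004); math.DG/0303224
\item[\mbox{[L2]}] Lee, Y.-I., Embedded special Lagrangian submanifolds in Calabi--Yau manifolds, Comm. Anal. Geom., 11 (2003)
\item[\mbox{[Lo]}] L\'opez, F.J., Uniform approximation by complete minimal surfaces of finite total curvature in $\R^3$, Trans. Amer. Math. Soc., 366 (2014)
\item[\mbox{[M]}] Marshall, S., Deformations of special Lagrangian submanifolds, D.Phil. thesis, Oxford, 2002
\item[\mbox{[P1]}] Pacini, T., Deformations of asymptotically conical special Lagrangian submanifolds, Pacific J. Math., 215 (2004)
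\item[\mbox{[P2]}] Pacini, T., Special Lagrangian conifolds, II: gluing constructions in $\C^m$, Proc. London Math. Soc., 107 (2013); arXiv:1109.3339
\item[\mbox{[RT]}] Rauch, J. and Taylor, M., Potential and scattering theory on wildly perturbed domains, J. Funct. Anal., 18 (1975)
\item[\mbox{[T]}] Taubes, C.H., The existence of anti-self-dual conformal structures, J. Differential Geom., 36 (1992)
\end{description}
\end{document}
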